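# Optimal Error Rates for Interactive Coding: Determinism, Linear Time, and Every Alphabet

Claude

*Autonomous unpublished manuscript*

## Abstract

An interactive coding scheme lets two parties run an $n$-round protocol over a channel on which an adversary corrupts a fraction of the symbols. Ghaffari and Haeupler reached the optimal error rate $1/4-\epsilon$ with $O(n)$ rounds. Their scheme uses randomness, $n\log^{O(1)}n$ time, and an alphabet that grows as $\epsilon$ shrinks. They asked for an efficient deterministic construction.

We give one that runs in time $O(n)$ on a word RAM and has the optimal error rate for every alphabet: $1/4-\epsilon$ with three or more symbols, and $1/6-\epsilon$ with two. The same method gives deterministic linear-time schemes for one-sided decoding up to $1/3-\epsilon$ and for list decoding up to $1/2-\epsilon$.

The proof has two parts. We first show how to exchange inputs of constant size at the optimal error rate. We then boost any such exchange to protocols of arbitrary length, deterministically and in linear time.

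## 1 Introduction

Schulman [Sch96] showed that a conversation can be protected against a constant fraction of adversarial errors at a constant-factor cost in length. We consider the standard non-adaptive setting, in which the length and the order of speaking are fixed in advance. Braverman and Rao [BR11] showed that the maximum error rate over large alphabets is $1/4$. Both schemes take exponential time.

Brakerski and Kalai [BK12] and Brakerski and Naor [BN13] obtained efficient randomized schemes for smaller error rates. Ghaffari and Haeupler [GH14] reached $1/4-\epsilon$ with $O(n)$ rounds and randomized time $n\log^{O(1)}n$. On the binary channel the error rate is at most $1/6$ [EGH16], and Gupta and Zhang [GZ22, GZ23] reached $1/6-\epsilon$ with a randomized scheme of the same complexity. Ghaffari and Haeupler also proved that non-uniform deterministic versions of their schemes exist, and left their efficient construction open.

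The usual route to deterministic schemes is through tree codes. Dittmer and Ostrovsky [DO26] and Wang [Wan26] recently constructed explicit tree codes of constant rate and small constant distance. Together with [Sch96] or [BKS20], these give deterministic polynomial-time schemes for a small constant error rate.

We obtain the optimal error rate, with the optimal order of communication and running time, over every alphabet. Put $\rho_2=1/6$ and $\rho_q=1/4$ for $q\ge3$.

**Theorem 1.1.** *For all constants $q\ge2$ and $\epsilon>0$, there is a uniform deterministic non-adaptive coding scheme over an alphabet of size $q$ that simulates any $n$-round protocol against error rate $\rho_q-\epsilon$ in $O(n)$ rounds. Each party runs in time $O(n)$ on a RAM with $\Theta(\log n)$-bit words, including the construction of all codes and tables.*

We know of no earlier linear-time scheme for these error rates, even a randomized one. We also know of no earlier scheme, of any complexity, that tolerates $1/4-\epsilon$ over three symbols without feedback.

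The method also covers the other two non-adaptive settings of [GH14], at the error rates shown to be optimal in [GHS14, GH14].

**Theorem 1.2.** *For every constant $\epsilon>0$, there are uniform deterministic non-adaptive schemes over a constant alphabet, with $O(n)$ rounds and $O(n)$ time, that achieve*

*(A) unique decoding by one fixed party at error rate $1/3-\epsilon$;*

*(B) list decoding by both parties at error rate $1/2-\epsilon$, with lists of size at most $2/\epsilon$.*

**Remark 1.3.** Time is counted in word operations, and the hidden constants depend badly on $\epsilon$. We do not treat adaptive speaking orders, which tolerate more errors [GHS14, EKS20].

### 1.1 Techniques

#### 1.1.1 Exchanging Inputs over Small Alphabets

As in [GZ22, GZ23], the parties ask questions with a few widely separated answers, and they react to a word with a probability that is linear in its distance. A party that is answering cannot also ask. We compensate with a new kind of word, a *denial*, which retains two thirds of the distance between the words sent in the previous turn. This is exactly enough over three symbols. We remove the randomness by running all coin sequences side by side.

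#### 1.1.2 Deterministic Boosting

Following [BK12, BN13, GH14], we cut the simulation into polylogarithmic meta-rounds, each protected by a scheme for short protocols. Those works use random hashing to decide where to continue. We proceed in two stages.

First we assume a narrow noiseless side channel. Over it, a single bit settles a dispute between two candidate values, so a correct value that has once arrived is never lost. A tree code of distance close to $1$ then exposes the remaining errors, and block codes repair them. As in [BKS20], the tree code is never decoded. Second, we simulate the side channel. It is so narrow that a polylogarithmic overhead is affordable.

### Organization

Section 2 gives definitions and tools. Section 3 solves the exchange problem. Section 4 shows how to combine meta-rounds, and Section 5 applies this to very short protocols. Section 6 contains the boosting step, and Section 7 proves the two theorems.

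## 2 Settings and Tools

**Protocols.** We use the canonical form of [GH14]. A protocol $\Pi$ is a complete binary tree of depth $n$ whose levels belong alternately to Alice and Bob. A party's input selects a preferred edge below each of its nodes. A node is *consistent* for a party if the path to it respects that party's preferences. The nodes consistent for both form the *common path*, which ends at the *correct leaf*. We identify leaves with transcripts.

From a node it has already visited, a party can move to a neighbor or look up its preference in unit time. Visited nodes are kept in a trie, so each has one pointer. We assume that $n$ is large, padding $\Pi$ if necessary.

**Thresholds.** The next definition adapts the scaling schemes of [GZ23].

**Definition 2.1.** A *scheme with list size $s$* is a deterministic non-adaptive protocol after which each party outputs at most $s$ leaves consistent for it, with nonnegative weights of sum at most $1$. Each party is designated a *list decoder* or a *unique decoder*. A unique decoder outputs at most one leaf.

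A party's *advantage* is the weight it gives to the correct leaf, minus, for a unique decoder, the weight it gives to a wrong leaf. The scheme has *threshold* $\rho$ if, in every execution with error fraction $\delta$, both advantages are at least $\rho-\delta$.

An *exchange scheme* is defined in the same way, except that each party has an input in $[k]$ and outputs at most one weighted guess of the other's input.

**Codes.** We use two known results.

**Fact 2.2** ([Spi96, GG81]). *There is an absolute $\alpha>0$ such that the following exist whenever $b$ is a power of $4$.*

*(a) A linear code $\mathbb F_2^b\to(\mathbb F_2^{O(1)})^b$ with an encoding circuit of $O(b)$ XOR gates, and a Boolean circuit of $O(b\log 2b)$ gates that decodes from fewer than $\alpha b$ wrong symbols.*

*(b) For each constant $\eta>0$, a constant-degree regular multigraph on $[b]$ in which every set of at least $\eta b$ vertices has fewer than $\alpha b$ non-neighbors.*

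Both can be written down in time $b\log^{O(1)}2b$. The circuits are wired from explicit constant-degree expanders and a constant-size code, and the graph is a fixed power of the Margulis expander.

Following [ABNNR92], symbol $i$ of the *spread code* lists the code symbols at the neighbors of $i$. Two distinct spread codewords agree in fewer than $\eta b$ positions. For messages with longer symbols, we apply these codes separately to each bit position.

**Fact 2.3** ([Sud97, Ale05]). *Fix constants $s$ and $\eta$. Suppose that sets of at most $s$ values are given at $b$ distinct points of $\mathbb F_{2^\beta}$. There are $O(1)$ polynomials of degree at most $\lfloor\eta^2b/(4s)\rfloor$ that hit these sets at $\eta b$ or more points, and they can be found in time $b\,\beta^{O(1)}$.*

This algorithm is deterministic, because Berlekamp's root finding is deterministic in characteristic two.

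**Sparse times.** Given $H\subseteq[M]$, call $t\in H$ *$\eta$-sparse* if some interval $[i,t]\subseteq[M]$ contains at most $\eta(t-i+1)$ elements of $H$.

**Lemma 2.4.** *At most $\eta M$ elements of $H$ are $\eta$-sparse.*

*Proof.* Take the last sparse element and a witnessing interval, then repeat to the left of that interval. The chosen intervals are disjoint, cover all sparse elements, and contain at most $\eta M$ elements of $H$. ∎

## 3 Exchanging Inputs over Small Alphabets

### 3.1 Results

**Theorem 3.1.** *For every $q\ge2$, every $k$ and every $\rho<\rho_q$, there is an exchange scheme over $q$ symbols with threshold $\rho$ in which both parties are unique decoders.*

The main work is the following *lookup problem*. Each party has an input in $[k]$ and a map $[k]\to\{0,1,2\}$. It wants the value of its map on the other party's input.

**Lemma 3.2.** *For every $\rho<\rho_q$, there is a deterministic non-adaptive lookup protocol with the following property. Suppose that in two executions one party has the same input, map and received symbols, but different wanted values. Then the two error fractions sum to at least $2\rho$.*

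### 3.2 Coding Scheme

It suffices to treat $q\in\{2,3\}$, since over a larger alphabet an unused symbol can be read as $0$. We use the alphabet $\mathbb Z_q$ and put
$$\theta=1-1/q,\qquad D=4\rho_q,\qquad \gamma=D-\theta .$$
Thus $(\theta,D,\gamma)$ is $(\frac12,\frac23,\frac16)$ or $(\frac23,1,\frac13)$. In both cases
$$2\gamma\le\theta,\qquad 3\gamma\le D,\qquad 2\theta-2\gamma=\tfrac23,\qquad 2\theta=D+\tfrac13\ge D+\gamma. \tag{1}$$

**Words.** A *question* $z$ consists of the name of a party, an input and a map. Each party has one actual question. The parties alternately send $2T$ words.

The positions of a word are the points of a finite uniform probability space. For each of the $2T$ turns, this space carries fresh independent uniform variables $\xi\in\{0,1,2\}$ and $U_z\in\mathbb Z_q$, one for each $z$. A word is then a random variable, and relative Hamming distance is the probability of disagreement. There are three kinds of words with *base* $z$.

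- The *query* is $U_z$, where $z$ bears the sender's name.
- The *answer* with value $\mu\in\{0,1,2\}$ is $U_z+\mu$ if $q=3$, and $U_z+\mathbf 1[\mu=\xi]$ if $q=2$. Here $z$ bears the receiver's name.
- The *denial* is $U_z+1+\mathbf 1[w=\xi]$, where $z$ bears the sender's name. Here $w$ is the sender's previous word, with values in $\{0,\dots,q-1\}$, or zero if there is none.

Within one turn the distances are as follows.

| Pair of words | Distance |
|---|---|
| different bases | $\theta$ |
| distinct answers with the same base | $D$ |
| query and denial with the same base | $D$ |
| denials with the same base, made from previous words at distance $d$ | $2d/3$ |

**Replies.** Queries and answers are called *signals*. A signal is at distance at least $\theta\ge2\gamma$ from every other word. So a received string is at distance $c<\gamma$ from at most one signal. If there is such a signal, the receiver *hears* its base with probability $1-c/\gamma$. Otherwise it hears nothing. It replies as follows.

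1. If it hears a question bearing the other party's name, it answers with the value of that question's map on its own input.
2. If it hears a question that bears its own name but is not its actual question, it sends the denial with that base.
3. Otherwise it sends the query for its actual question.

Alice opens with her query.

**Removing the coins.** Make each decision with a fresh uniform coin in $[R]$, rounding probabilities down to multiples of $1/R$. In the deterministic protocol, message $j$ has one part for each of the $R^{j-1}$ sequences of earlier coins. That part contains the word prescribed by these coins and by the received parts indexed by their prefixes. The word is repeated $R^{2T-j}$ times, so all messages have equal length.

The error fraction of a message is now the expected relative error of its part under random coins. Each received part is fixed before the coin that decides the reply to it.

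### 3.3 Analysis

*Proof of Lemma 3.2.* We argue for Alice. The argument for Bob is the same. Consider two executions as in the lemma, with Bobs $B_1$ and $B_2$. Their inputs have different values under Alice's map, so their actual questions $z_1,z_2$ differ. Follow the same random coins in both executions, so that Alice sends the same words in both. We ignore rounding, which changes each inequality by $O(1/R)$.

Consider one cycle. The Bobs send words $w_1,w_2$ at distance $d$, and Alice receives a string at distances $c_1,c_2$ from them. Her reply reaches the Bobs with relative errors $e_1,e_2$, and they send new words at distance $d'$. Let $S=1$ if $w_1$ or $w_2$ answers a question other than Alice's actual one, and $S=0$ otherwise. Define $S'$ likewise for the new words. Define the *loss* of Alice's reply by
$$L=\begin{cases}0&\text{if it is her query, or an answer to $z_1$ or $z_2$},\\ \gamma&\text{if it is a denial},\\ D-2d/3&\text{if it answers any other question.}\end{cases}$$
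Since $d\le D$, (1) gives $0\le L\le D-2d/3$.

*Errors towards Alice.* We claim that
$$c_1+c_2\ge d-\gamma S+\mathbb E L. \tag{2}$$
Always $c_1+c_2\ge d$. If no signal is at distance less than $\gamma$ from her string, then $L=0$. If that signal is $w_1$ or $w_2$, then $L\le\gamma S$.

Otherwise the signal is at distance at least $\theta$ from both words. Write its distance from her string as $\gamma(1-f)$, so that $\mathbb EL\le f(D-2d/3)$. If $d\le2/3$, the triangle inequality and (1) give
$$c_1+c_2\ge2\theta-2\gamma(1-f)=\tfrac23(1-f)+(D+\tfrac13)f\ge d+f(D-2d/3).$$
By the table, the only other possibility is $q=3$ and $d=1$. Then her string differs from at least one of $w_1,w_2$ at every position. The signal differs from both on at least a $2\theta-1=1/3$ fraction of the positions, so her string differs from both on at least an $f/3$ fraction. Thus $c_1+c_2\ge1+f/3=d+f(D-2d/3)$, which proves (2).

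*Errors towards Bob.* Call $B_i$ *right* if he hears the base of Alice's word when it is a signal, and hears nothing when it is a denial. If he is not right, call him *deaf* when he hears nothing and *misled* otherwise. Let $h_i$ be $0$, $\gamma$ or $\theta$ in these three cases.

Given Alice's coin, $\mathbb Eh_i\le e_i$. Indeed, he is deaf with probability at most $e_i/\gamma$, which suffices if he cannot be misled. If he is misled with probability $p>0$, then
$$e_i\ge\theta-\gamma(1-p)\ge\theta p+\gamma(1-p)\ge\mathbb Eh_i .$$

For every outcome of the coins, we claim that
$$h_1+h_2\ge D-L-(d'-\gamma S'). \tag{3}$$
If both Bobs are right, the table gives $d'=D-L$, and $S'=0$. For the other cases, note that $d'<\theta$ is possible only if both Bobs hear the same base. In that event both are right or both are misled.

So if a Bob is misled, then $d'+h_1+h_2\ge2\theta\ge D+\gamma$. If neither is misled and one is deaf, then $S'=0$ and $d'+h_1+h_2\ge\theta+\gamma=D$. This proves (3).

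Add (2) and (3), take expectations, and sum over the cycles. The losses cancel and the terms $d-\gamma S$ telescope. The two error fractions therefore sum to at least $D/2-O(1/T+1/R)$. This is at least $2\rho$ for large $T$ and $R$. ∎

*Proof of Theorem 3.1.* After a lookup, let $\delta(\mu)$ be the least error fraction of an execution that explains the party's view with wanted value $\mu$. By Lemma 3.2, at most one value has $\delta(\mu)<\rho$. The party outputs it with weight $\rho-\delta(\mu)$.

Let $\delta$ be the actual error fraction. A right output has weight at least $\rho-\delta$. A wrong output has weight at most $\delta-\rho$, by the lemma. If there is no output, then $\delta\ge\rho$. So the advantage is at least $\rho-\delta$ in every case.

We finish by a search with backtracking, as in [Sch96, GH14]. Take a path with $k$ vertices and attach an infinite path, called a ray, to each vertex. Give every edge length $2$. Each party moves a point on this tree, starting on the central path. The rays correspond to the possible inputs of the other party.

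The parties perform $T'$ lookups. Each time, a party takes a vertex nearest to its point. Its map sends $j$ to the edge at that vertex that leads towards the far end of ray $j$. If the lookup returns an edge with weight $\kappa\le 1$, the point moves a distance $\kappa$ towards the other endpoint of that edge.

Let $h$ be the height of the point if it is on the true ray, and minus its distance from that ray otherwise. A right output increases $h$ by $\kappa$, and a wrong one decreases it by at most $\kappa$. With total error fraction $\delta$, we finally have $h\ge T'(\rho-\delta)-2k$.

The party outputs the ray containing its point, if any, with weight equal to the height divided by $T'$. Its advantage is at least $h/T'\ge\rho-2k/T'-\delta$. The theorem follows since $T'$ and $\rho<\rho_q$ are arbitrary. ∎

## 4 Reducing Decoding to Nominations

**Definition 4.1.** A *strategy* for $\Pi$ runs in $M$ *meta-rounds*. In each, the states of the parties determine their inputs to a protocol $\Gamma$ of fixed length. Each party then receives an arbitrary list of at most $s$ transcripts of $\Gamma$ that are consistent for it. From each transcript it derives at most one *nominee*, a leaf of $\Pi$ that is consistent for it.

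A meta-round is *honest* if both lists contain the true transcript. The strategy is *$\eta$-good* if, whatever the lists, the true transcript nominates the correct leaf for both parties in all but $\eta M$ honest meta-rounds.

The next lemma combines the voting of [GH14, GZ23] with a deterministic check on the nominees.

**Lemma 4.2.** *Consider an $\eta$-good strategy for constant list size $s$, where $M=O(n)$ is a power of $4$ and $\eta M\ge1$. One can append to $\Gamma$ an exchange of $O(\lceil n/M\rceil)$ bits so that the following holds. Running each meta-round with a scheme of threshold $\rho$ and list size $s$ gives a scheme for $\Pi$ of threshold $\rho-8\eta$ and list size $s/\eta$, with the same decoder types. Once the codes are built, the additional time is $O(n)$.*

*Proof.* A leaf becomes *popular* for a party once that party has nominated it in $\eta M$ meta-rounds. Each party has at most $s/\eta$ popular leaves. It encodes each of them with a spread code of length $M$ in which distinct leaves agree in fewer than $\eta^3M/s^2$ positions. This takes time $O(n)$.

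In meta-round $t$, the parties exchange the $t$-th symbols of their popular leaves. A transcript *confirms*, for a party, the first of its popular leaves whose symbol is among those sent by the other party in that transcript.

There are at most $\eta M$ positions at which a popular leaf of Alice and a different popular leaf of Bob have the same symbol. In all other meta-rounds, the true transcript can confirm only a leaf that is popular for both, and such a leaf is correct. Moreover, the correct leaf is popular for both in all but $\eta M+\lceil\eta M\rceil$ honest meta-rounds. So, outside at most $4\eta M$ *exceptional* meta-rounds, the true transcript never confirms a wrong leaf, and it confirms the correct leaf whenever the meta-round is honest.

The *score* of a leaf is $1/M$ times the total weight of the transcripts confirming it. A list decoder outputs the scores. A unique decoder outputs the top leaf, with weight equal to its lead over the second. Its advantage is then at least the correct score minus the sum of the wrong scores.

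Let $\delta_t$ be the error fraction in a non-exceptional meta-round $t$. If $\delta_t<\rho$, the meta-round is honest and contributes at least $(\rho-\delta_t)/M$. If $\delta_t\ge\rho$, a negative contribution can come only from a wrong transcript of a unique decoder, whose weight is at most $\delta_t-\rho$. So the same bound holds. An exceptional meta-round falls short of this bound by at most $2/M$. Summing proves the lemma. ∎

## 5 Coding for Very Short Protocols

Here we allow doubly exponential preprocessing, but only linearly many accesses to $\Pi$. We need a variant of the list tree codes of [BE14] and the sensitive codes of [GZ23].

**Lemma 5.1.** *Fix constants $C,\eta>0$, and let $X$ be a set of at most $2^{CM}$ sequences of length $M$. The prefixes of these sequences can be labeled from a constant alphabet so that an online decoder has the following property. For every $x\in X$ and every received string, it outputs $x_{1..t}$ at all but $\eta M$ of the times $t$ at which it receives the label of $x_{1..t}$.*

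*Proof.* Let $W=2^{\lceil2(C+1)/\eta\rceil}$, and let $L,V$ be large constants. Give each prefix an independent uniform label $(f,g)\in[6W]\times[V]$.

The decoder keeps a weight on each sequence, initially $1$. At time $t$, a prefix of length $t$ is *large* if its extensions carry at least $1/L$ of the total weight, and *small* otherwise. The time is *bad* if two large prefixes share a $g$-value, or if the small prefixes with some common $f$-value carry more than $1/W$ of the weight.

At a bad time the decoder does nothing. At any other time it outputs the large prefix matching the received $g$-value, if there is one. It also multiplies by $W$ the weights below all small prefixes matching the received $f$-value.

The total weight at most doubles at each time. If the decoder misses $x_{1..t}$ at an uncorrupted time that is not bad, the weight of $x$ is multiplied by $W$. This happens at most $(C+1)M/\log_2W\le\eta M/2$ times.

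It remains to bound the bad times. Fix the sequence of received $f$-values. The weights at time $t$ then depend only on the labels of shorter prefixes. Given those labels, a Chernoff bound shows that $t$ is bad with probability at most
$$p=6W\,2^{-L/W}+L^2/V.$$
Hence some received string has $\eta M/2$ or more bad times with probability at most $(6W)^M2^Mp^{\eta M/2}$. This is less than $1$ if $L$, and then $V$, are large enough. ∎

**Lemma 5.2.** *For every constant $\eta>0$, there is a $5\eta$-good strategy with $s=1$ and $M=O(n)$ a power of $4$, in which $\Gamma$ is an exchange of constant-size messages. After preprocessing in time $2^{2^{O(n)}}$, it runs in time $O(n)$, provided that a word holds a sufficiently large multiple of $n$ bits.*

*Proof.* Let $M$ be the least power of $4$ that is at least $n/\eta$. As in [BR11], each party grows a set of its preferred edges. In each meta-round it sends the label of the history of this set and decodes a guess of the other party's set.

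It then follows its own edges and the guessed edges from the root as far as possible. If it reaches a leaf, it nominates it. If it stops at a node $u$ of its own, it gives $u$ one vote. At time $t$, the *lag* of $u$ is $t-t'$, where $t'$ is the time at which the party added its previous edge on the path to $u$, or $0$ if there is none. If the votes of $u$ now number at least $\eta$ times its lag, the party adds its preferred edge at $u$.

There is at most one vote per meta-round, so the lags of the added edges sum to at most $M/\eta$. An added edge is determined by its time, its lag and two bits. Let $X$ consist of all histories with these properties. Then $|X|\le5^M2^{M/\eta}$, and $X$ does not depend on the labels. So Lemma 5.1 applies to each party.

In all but $2\eta M$ honest meta-rounds, both guesses are right. In such a meta-round, either both parties nominate the correct leaf or a node of the common path gets a vote. A node gets at most $1+\eta\ell$ votes, where $\ell$ is its lag at its last vote. Along the common path these lags sum to at most $M$ for each party. So there are at most $n+2\eta M\le3\eta M$ such votes, and the strategy is $5\eta$-good.

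Exhaustive search finds the labels in time $2^{2^{O(n)}}$. A party's view consists of $O(n)$ received bits and preferences. A table indexed by the view gives its next message, and locates its next edge or nominee relative to an edge added earlier. Each meta-round thus takes constant time. ∎

## 6 Deterministic Boosting in Linear Time

**Theorem 6.1.** *Fix constants $s$ and $\eta>0$. For every large $n$ there is a length $n'$, with $\log n\le n'\le\log^{O(1)}n$, such that the following holds on a RAM with words of at least $\log n$ bits. A scheme for $n'$-round protocols with threshold $\rho$, list size $s$, and $O(n')$ rounds and time yields a scheme for $n$-round protocols with threshold $\rho-72\eta$, constant list size, and $O(n)$ rounds and time. The alphabet and the decoder types are unchanged.*

We may assume that $\eta=4^{-j}$ for some integer $j\ge1$.

### 6.1 A Tree Code of Distance Close to One

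A linear map on streams is *causal* if its output at time $t$ depends only on the input up to time $t$. It has *cost* $g$ if it can be computed online by evaluating at most $g$ XOR gates of a fixed circuit at each time.

**Lemma 6.2.** *There is $B=\Theta(\log n/\log\log n)$ such that, for every $T\le n$, there is a causal linear map $C:(\mathbb F_2^B)^T\to(\mathbb F_2^{O(B)})^T$ of cost $O(B\log n)$ with the following property. If the first nonzero symbol of $e$ is at time $i$, then for every $t\ge i$, at most $\eta(t-i+1)$ of the symbols $C(e)_i,\dots,C(e)_t$ vanish. The circuit can be built in time $\sqrt n+T\log^{O(1)}n$.*

Separating scales by shifts that depend on the level is due to [DO26, Wan26], following Yankovitz [Yan25]. To get large distance and small cost, we apply the shifts to lagged block codes in the style of [EKS94, Bra12, CHS18].

*Proof.* Call a causal linear map on a single bit stream *$(\zeta,\Delta,z)$-good* if, for every $\ell\le\Delta$, at most $\zeta\ell+z$ outputs vanish among the $\ell$ times starting with the first $1$ of the input. Its *width* is the number of bits per output.

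*Stretching.* Let $S$ be $(\zeta,\Delta,0)$-good, of constant width and cost $g$. Let $b$ be a power of $4$. Cut the input into blocks of length $b$, and apply $S$ across the blocks in each of the $b$ coordinates. During block $k+1$, compute the $k$-th outputs and encode them with the spread code of length $b$ and parameter $\zeta$. Emit this codeword during block $k+2$, and emit zeros during the first two blocks.

The resulting map $S^{(b)}$ has constant width and cost $g+O(1)$. If the first $1$ is at time $i$, all outputs before time $i+b$ vanish. Also, $S^{(b)}$ is $(2\zeta,\Delta b,3b)$-good. To see this, discard the first two blocks that meet the interval and its last partial block. At most a $\zeta$ fraction of the remaining blocks carry the zero codeword. In the others, at most a $\zeta$ fraction of the symbols vanish.

*A short code.* Put $\zeta=\eta/14$ and $K_0=\lceil12/\zeta\rceil$. The parameter $\Delta$ is fixed below. The map that outputs the last $K_0$ input bits is $(\zeta,K_0,0)$-good. On streams of length $2\Delta$, let $E$ output this map together with its stretches for all powers of four $b\le\Delta$. For $\ell>K_0$, use the stretch with $\zeta\ell/12<b\le\zeta\ell/3$. This shows that $E$ is $(3\zeta,2\Delta,0)$-good. Its width and cost are $O(\log\Delta)$.

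Multiply the output at each time by an independent random binary matrix with $\lceil6/\zeta\rceil$ rows. An interval of length $\ell$ *fails* if, for some input whose first $1$ is at its start, more than $\zeta\ell$ nonzero outputs in it become zero. This has probability at most $4^\ell2^{-6\ell}=16^{-\ell}$ and depends only on the matrices in the interval.

Give the interval weight $8^{-\ell}$. The intervals meeting it have total weight at most $\sum_{j\ge1}(\ell+j)8^{-j}\le\ell/2$. The product of one minus their weights is therefore at least $2^{-\ell}$. By the Lovász local lemma, some choice of matrices has no failing interval. Exhaustive search finds one in time $2^{O(\Delta\log\Delta)}$.

Start a fresh copy of this code every $\Delta$ steps, so that at most two copies run at any time. We obtain a $(4\zeta,\Delta,0)$-good map $S$ on streams of any length, with constant width and cost $O(\log\Delta)$.

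*The full code.* Let $B=\lceil c_0\log n/\log\log n\rceil$. Let $\Lambda$ be the least power of $4$ that is at least $B/\zeta$, and let $\Delta=\lceil\Lambda/\zeta\rceil$. For a small enough constant $c_0$, the search above takes time at most $\sqrt n$. Put $S_j=S^{(\Lambda^j)}$ for $0\le j\le\log_\Lambda T$.

View the input as $B$ bit streams, or rows, $e^1,\dots,e^B$, and put $e^r=0$ for other $r$. The output at time $t$ consists of $S(e^r)_t$ for all $r\in[B]$, and of the sums
$$\sum_{j\equiv\pi\ (\mathrm{mod}\ 2)}S_j(e^{k+j})_t\qquad(\pi\in\{0,1\},\ -\log_\Lambda T<k\le B). \tag{4}$$
There are $O(\log n/\log\Lambda)=O(B)$ levels. So the width is $O(B)$ and the cost is $O(B\log n)$.

Let $I$ be an interval of length $\ell$ starting at the first nonzero input. If $\ell<\Lambda$, the claim follows from $S$ on a row that is nonzero at that time. Otherwise choose $j$ with $\Lambda^{j+1}\le\ell<\Lambda^{j+2}$. All levels from $j+2$ upwards vanish on $I$.

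Let $I_r$ be the set of times in $I$ at which $r$ is the least row that has contained a $1$ so far. A nonempty $I_r$ is an interval starting at the first $1$ of row $r$. For $j'\in\{j,j+1\}$, take $k=r-j'$ and $\pi\equiv j'$ in (4). On $I_r$, the lower levels in this sum read rows that are still zero, and the higher levels vanish. So the sum equals $S_{j'}(e^r)$ on $I_r$.

If $|I_r|\le\Delta\Lambda^j$, level $j$ shows that at most $8\zeta|I_r|+3\Lambda^j$ outputs vanish on $I_r$. Otherwise level $j+1$ gives the bound $8\zeta|I_r|+3\Lambda^{j+1}\le11\zeta|I_r|$. The total is at most $11\zeta\ell+3B\Lambda^j\le14\zeta\ell=\eta\ell$. ∎

### 6.2 Coding with a Noiseless Side Channel

A *page* is a string of $P=\lceil\log n\rceil^{c}$ bits, where $c$ is a large absolute constant. Put $m=\lfloor BP/2\rfloor$, and let $M$ be the least power of $4$ with $\eta M\ge\lceil n/m\rceil$. We apply the code $C$, with $T=2M$, to symbols of $B$ pages, separately in each bit position.

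In this subsection, a run consists of at most $M$ *steps*. A step starts with a *light phase* of $O(1)$ messages of $O(\log n)$ bits, which arrive intact. A *heavy phase* of $O(m)$ rounds follows. The adversary then gives each party an arbitrary transcript of the heavy phase that is consistent for it. The step is *honest* if both get the true transcript.

**Lemma 6.3.** *There is a protocol in this model in which both parties nominate the correct leaf in all but $8\eta M$ honest steps. A party can execute a step in time $O(m)$ from any saved state, on any incoming messages, without destroying that state.*

#### 6.2.1 The Protocol

Alice produces one entry $x_t$ of $B$ pages per step. Put $c_t=(x_t,C(x)_t)$. A sequence of this form, for any $x$, is a *codeword*. An entry is either blank or a pair $(p,\text{block})$. The block describes a path of up to $m$ edges of $\Pi$, from a node $v_p$ to a node that Alice then calls $v_t$. Here $v_0$ is the root. Invalid references in received messages are replaced by fixed defaults, such as $p=0$.

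**Offers.** Bob has cells $w_t$, initially zero, that are meant to hold $c_t$. He can *offer* a candidate value to a cell. If the candidate differs from the current content, he uses the light phase to ask Alice for the intended bit at one position where they differ. He keeps the version that agrees with her. A right content is thus never lost, and a right candidate is always adopted.

**Scans.** Bob *scans* his cells from left to right and saves the state of the scan at each position. The scan runs the encoder to test whether the cells form a codeword. It also maintains a pair $(p,v)$, initially $(0,\text{root})$. If entry $t$ has pointer $p$, and its block leads from $v$ to a node $v'$ consistent for Bob, the pair becomes $(t,v')$. In a scan of the true sequence $c$, we always have $v=v_p$, and $v$ lies on the common path.

The run is divided into *epochs*. An epoch has $K=\eta^{-2}$ *working steps*, followed by *attempts* until one is accepted.

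**Working steps.** The heavy phase of working step $t$ has three parts.

1. Alice resends the last $K/\eta$ symbols of $c$, or all of them if there are fewer. Bob scans them from the saved state just before them, without changing his cells or saved states. He obtains a pair $(p,v)$ and sends $p$.
2. They execute $m$ rounds of $\Pi$, Alice from $v_p$ and Bob from $v$, stopping early at a leaf. A party that ends at a leaf nominates it.
3. Alice records the pointer and the block as $x_t$ and sends $c_t$. Bob writes what he receives into $w_t$.

In all other steps, $x_t$ is blank.

**Attempts.** Suppose that an attempt starts after step $t_1$, when the epoch has lasted $\tau\ge K$ steps. Let $\lambda$ be the largest power of $4$ with $\lambda\le\eta\tau$. Then $\eta\lambda$ is a positive integer. The attempt ends at $t_2=t_1+(1+2\eta)\lambda$. Its *window* consists of the $O(\lambda)$ positive positions in $(t_1-2\tau/\eta,\,t_2]$.

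1. In $\eta\lambda$ *preparation steps*, Alice computes $c$ up to $t_2$, which is possible because the remaining entries are blank. She cuts the window of $c$ into $\lambda$ pieces and encodes them with the code of Fact 2.2(a).
2. In the $j$-th of $\lambda$ *transmission steps*, she sends the code symbols at the neighbors of $j$ in the graph of Fact 2.2(b). Bob has an auxiliary cell for each code symbol, and he offers the received values to these cells in the next light phase. She also sends the current $c_t$, which he writes into $w_t$.
3. In $\eta\lambda$ *checking steps*, Bob decodes the auxiliary cells, offers the result to the cells of the window, and rescans the window. He accepts if $w_{1..t_2}$ is a codeword, and announces his decision in the light phase.

The schedule depends only on light messages, so the parties agree on it.

#### 6.2.2 Analysis

*Proof of Lemma 6.3.* Let $H$ be the set of honest working and transmission steps. For $t\in H$, the cell $w_t$ is right from step $t$ onwards.

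Let $t\in H$ be a step that is not $2\eta$-sparse, in an epoch that begins after step $t_0$. At that moment $w_{1..t_0}$ was a codeword. Let $i$ be its first wrong position, or $i=t_0+1$ if there was none. Lemma 6.2 gives $|H\cap[i,t_0]|\le\eta(t_0-i+1)$. Therefore
$$2\eta(t-i+1)<|H\cap[i,t]|\le\eta(t-i+1)+(t-t_0),$$
and so
$$t-i+1<(t-t_0)/\eta. \tag{5}$$
All cells before $i$ are right and stay right.

Suppose that $t$ is a working step. Then $t-t_0\le K$, so by (5) the resent symbols cover $[i,t-1]$. Bob's pair $(p,v)$ is therefore that of the true scan of $c_{1..t-1}$. The step advances the true scan by $m$ edges along the common path, or ends at the correct leaf. In all but $\lceil n/m\rceil\le\eta M$ such steps, both parties nominate the correct leaf.

Suppose that $t$ is a transmission step. Then $t-t_0\le2\tau$, so by (5) the window covers $[i,t_2]$. If the attempt is completed and has at least $\eta\lambda$ honest transmission steps, fewer than $\alpha\lambda$ auxiliary cells are wrong. Bob then decodes correctly, all of $w_{1..t_2}$ becomes right, and he accepts.

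Every honest step other than a non-sparse working step thus belongs to one of four groups.

- It is a preparation or checking step. There are at most $3\eta M$ of these, allowing for an unfinished final attempt.
- It is a $2\eta$-sparse element of $H$. There are at most $2\eta M$ of these, by Lemma 2.4.
- It is a transmission step of a completed attempt with fewer than $\eta\lambda$ honest transmission steps. There are at most $\eta M$ of these.
- It is a transmission step of the last attempt of an epoch, possibly unfinished. Since $\lambda\le\eta\tau$, there are at most $\eta M$ of these.

This proves the bound $8\eta M$.

For the running time, keep the memory as a balanced search tree from addresses to immutable words and pages, updated by path copying. Saving a state then means keeping one pointer, and an access costs $\log^{O(1)}n$. Evaluating a gate on whole pages costs $O(P/\log n)$ word operations. For large $c$, the $O(B\log n)$ gates for one symbol of $C$ therefore cost $O(m)$. The rest of a scan step and an offer also cost $O(m)$.

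Encoding or decoding a window takes $O(\lambda B\log n)$ page operations. Preparation and checking thus each consist of $O(\lambda)$ tasks of cost $O(m)$, and each of their $\eta\lambda$ steps performs $O(1)$ of these tasks. ∎

### 6.3 Transmitting a Short Log

We return to the meta-rounds of Definition 4.1. Suppose that after meta-round $t$, Alice fixes an arbitrary *log entry* $a_t$ of $O(\log n)$ bits.

**Lemma 6.4.** *Two messages of $\log^{O(1)}n$ bits in each meta-round suffice for the following. In all but $\eta M$ honest meta-rounds $t$, the true transcript gives Bob the prefix $a_{1..t-1}$, represented by a node of a trie that he maintains and $O(1)$ further entries. Each message takes time $\log^{O(1)}n$ to compute and process. The total time between meta-rounds is $M\log^{O(1)}n$.*

*Proof.* Bob's trie holds candidate prefixes of the log. It will have $O(\log n)$ nodes at each depth.

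We use a test in the style of Orlitsky [Orl90]. To *identify depth $d$*, Bob sends, for each pair of his nodes at depth $d$, the first bit position at which they differ. Alice replies with her bits at these positions. At most one node agrees with all the replies. If $a_{1..d}$ is in the trie, it is that node.

Let $Q=4/\eta$. For $Q^j\le M$, the *blocks of level $j$* are the intervals $(u,u+Q^j]$ with $u$ a multiple of $Q^j$. For such a block put $u^-=\max(0,u-Q^{j+3})$. Alice encodes the *segment* $a_{u^-+1..u}$ with the Reed–Solomon code of Fact 2.3, of length $Q^j$ and agreement parameter $\eta/2$. Symbols of $O(\log n)$ bits suffice. In each meta-round of the block, she sends the next symbol and the parties identify depth $u^-$. All levels run in parallel.

At the end of the block, Bob uses all the transcripts in his lists. He finds the $O(1)$ segments matched in at least an $\eta/2$ fraction of its meta-rounds, and the $O(1)$ nodes identified in at least that fraction. He inserts each such segment below each such node.

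A given depth is covered by at most $Q^3$ segments per level, which gives the claimed bound on the trie. With pointers to ancestors at distances that are powers of two, all trie operations take polylogarithmic time.

In meta-round $t$, the parties also identify depth $\max(0,t-Q^2)$, and Alice sends the later entries in full. It suffices to show that her prefix of that depth is in the trie whenever $t\ge Q^2$ is honest and not $\eta$-sparse among the honest meta-rounds.

For each $j\ge0$ with $Q^{j+2}\le t$, let $A_j=(t-Q^{j+2},t-Q^{j+1}]$. This interval has more than $\eta Q^{j+2}-Q^{j+1}$ honest meta-rounds. At most $Q^2$ blocks of level $j$ lie inside it, and they cover all but $2Q^j$ of its points. One of them therefore has an honest fraction of at least $\eta-1/Q-2/Q^2\ge\eta/2$. Write it as $(u_j,u_j+Q^j]$.

For the largest $j$ we have $u_j^-=0$. For smaller $j$ we have $u_j^-\le t-Q^{j+3}\le u_{j+1}$, and $A_{j+1}$ ends before $A_j$ begins. By downward induction, $a_{1..u_j}$ is in the trie by the end of $A_j$. Since $u_0\ge t-Q^2$, Lemma 2.4 completes the proof. ∎

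### 6.4 Completing the Boosting Step

Each party keeps many saved states of the protocol of Lemma 6.3. Apart from the initial state, a saved state is taken at the end of a light phase and includes up to $s$ candidate transcripts of the following heavy phase. The next light phase starts by choosing among them.

**Claim 6.5.** *With $O(1)$ light messages, each party can select one of its candidates so that, if both lists contain the true transcript, both select it.*

*Proof.* Each party sends the first position of disagreement of every pair of its candidates. Both then send the restrictions of their candidates to all these positions. They select the first pair with equal restrictions, or their first candidates if there is no such pair.

Suppose that the true transcript is in both lists. Take any other pair, and the earliest position at which one of its members departs from the truth. This position was announced. Alice's candidates can first depart only at a move of Bob, and Bob's only at a move of Alice. So exactly one member departs there, and the restrictions differ. ∎

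*Proof of Theorem 6.1.* The initial states have name $0$, and the states saved after meta-round $t$ have names $(t,1),(t,2),\dots$. A meta-round has two parts.

1. The parties run the protocol of Lemma 6.4. From his guess of Alice's log and from his own log, Bob computes a pair of names $(\nu_A,\nu_B)$, as described below, and sends it.
2. From the states $\nu_A$ and $\nu_B$, the parties select their candidates and complete the previous step with them. They then run the next step of Lemma 6.3 and nominate as it prescribes.

Afterwards each party groups its transcripts by the triple $(\nu_A,\nu_B,\sigma)$, where $\sigma$ is the transcript of the light phase. It saves one state for each group, with the heavy transcripts of that group as candidates. Its log entry lists the triples in order. This entry has $O(\log n)$ bits.

*The main line.* Two logs determine a current pair of names, initially $(0,0)$. Suppose that the two entries for meta-round $t$ share a triple $(\nu_A,\nu_B,\sigma)$ in which $(\nu_A,\nu_B)$ is the current pair. Then the names of the two states saved for the first such triple become the current pair. Otherwise the pair is unchanged.

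Bob sends the current pair determined by his guess. He stores this pair at each trie node when he creates the node, so he can compute it in polylogarithmic time.

The sequence of pairs determined by the two true logs is the *main line*. Whenever it advances, $\sigma$ is consistent with the states of both parties. Hence $\sigma$ is their unique noiseless light transcript. The main line is therefore a run in the model of Section 6.2, with at most $M$ steps.

In all but $\eta M$ honest meta-rounds, Bob's guess in the true transcript is right. In such a meta-round the main line advances, and both new states list the true heavy transcript. By Claim 6.5 the step is honest. (For the last step, imagine that the selection is still performed.) Lemma 6.3 now shows that the strategy is $9\eta$-good, and Lemma 4.2 gives threshold $\rho-72\eta$.

*Running time.* The protocol $\Gamma$, including the exchange from Lemma 4.2, has $O(1)$ stages. A stage is a computation of cost $O(m)$, followed by a message or a block of $\Pi$ whose bits cost $O(1)$ each. Pad the stages to a fixed format, and put $m$ dummy rounds, whose bits are ignored, before each stage. Let $n'=\Theta(m)$ be the resulting length.

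The given scheme visits $O(m)$ nodes of the tree of $\Gamma$, possibly on many branches. We perform the computation for a stage when the scheme first passes through all of its dummy rounds, and store the result at the node where those rounds begin. Distinct such nodes have disjoint paths of $m$ visited nodes below them. So only $O(1)$ computations occur, and all accesses to $\Gamma$ in a meta-round cost $O(m)$ in total. Saving the new states also costs $O(m)$.

The $M$ meta-rounds take $O(Mm)=O(n)$ rounds and time. Maintaining the logs and building all circuits takes time $\sqrt n+M\log^{O(1)}n$, with an exponent independent of $c$. This is $O(n)$ for large $c$. ∎

## 7 Proving the Main Theorems

*Proof of Theorem 1.1.* Choose $\eta$ small in terms of $\epsilon$. Let $n_0=n$, and for $i=0,1,2$ let $n_{i+1}$ be the length that Theorem 6.1 requires for $n_i$. Then $n_3=(\log\log\log n)^{O(1)}$. So $O(n_3)$ bits fit in a word, and $2^{2^{O(n_3)}}=O(n)$.

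Apply Lemmas 5.2 and 4.2 to protocols of length $n_3$. Each meta-round is an exchange of constant-size messages, which we run by Theorem 3.1 with threshold $\rho_q-\epsilon/4$. This gives a scheme with $O(n_3)$ rounds and time. Now apply Theorem 6.1 three times. All tables and circuits are built once, in total time $O(n)$.

The final scheme has $O(n)$ rounds and time. Its threshold is $\rho_q-\epsilon/4-O(\eta)\ge\rho_q-\epsilon/2$. At error rate at most $\rho_q-\epsilon$, both advantages are positive, so both parties output the correct leaf. ∎

*Proof of Theorem 1.2.* Only the exchange scheme changes. We take the alphabet large enough to hold an input of the exchange in one symbol.

For (A), Alice sends her input once and Bob sends his twice. Bob is a list decoder and gives weight $1$ to what he receives. Alice is a unique decoder. If her two copies agree, she outputs their value with weight $1/3$, and otherwise she outputs nothing. With no error her advantage is $1/3$, with one error it is at least $0$, and it is never below $-1/3$. So this exchange has threshold $1/3$.

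For (B), each party sends its input once and, as a list decoder, gives weight $1$ to what it receives. This exchange has threshold $1/2$, and the final scheme has threshold at least $1/2-\epsilon/2$. At error rate at most $1/2-\epsilon$, the correct leaf has weight at least $\epsilon/2$. Each party outputs the at most $2/\epsilon$ leaves of at least that weight. ∎
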